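# The Erdős–Szekeres conjecture holds up to a quasi-polynomial factor

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathrm{ES}(n)$ be the least integer such that any $\mathrm{ES}(n)$ points in general position in the plane contain $n$ points in convex position. Erdős and Szekeres conjectured that $\mathrm{ES}(n)=2^{n-2}+1$. We prove that $\mathrm{ES}(n)\le 2^{n+O(\log^6 n)}$. This improves the bound $2^{n+O(n^{1/3})}$ of Hu, Shao and Shen.

## 1. Introduction

Erdős and Szekeres [6, 7] proved that
$$2^{n-2}+1\le \mathrm{ES}(n)\le\binom{2n-4}{n-2}+1$$
and conjectured that the lower bound is exact. Suk [11] proved $\mathrm{ES}(n)\le 2^{n+O(n^{2/3}\log n)}$. Holmsen, Mojarrad, Pach and Tardos [8] reduced the error in the exponent to $O(\sqrt{n\log n})$. The best previous bound known to us is $2^{n+O(n^{1/3})}$, due to Hu, Shao and Shen [9]. Baek and Balko [2] obtained the conjectured value for a relaxation of convex position.

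We make the error polylogarithmic.

**Theorem 1.** *There is an absolute constant $C$ such that, for all $n\ge3$,*
$$\mathrm{ES}(n)\le 2^{\,n+C(\log_2 n)^6}.$$

We have not optimized the exponent $6$. The exact conjecture remains open.

**Outline.** As in [9] (see also [2, 10]), we encode the points by distinct lattice paths and shorten the paths in $O(\log n)$ rounds. The geometric input, Lemma 3, is a variant of the reduction theorem of [9]. It shortens the encoding of a set whose paths are close together.

In [9], one pays for all points discarded in passing to such a set. We instead measure the size of a set relative to a weight on paths, and we localize the set and the weight together, at very little cost. The difficulty is that the shortened paths might have much smaller weight than the old ones. Our main new tool, the rigidity statement in Theorem 7, rules this out: two compatible encodings of a relatively dense set are close in edit distance on average.

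The partition of unity in Lemma 5 adapts the binary tree mechanism from differential privacy [3, 5]. See [1, 4] for related mechanisms that tolerate insertions. Everything we use is proved below.

**Conventions.** Throughout, $n$ is sufficiently large, $L=\log_2 n$, and implied constants are absolute. Distances in $\mathbb Z^2$ are in the maximum norm.

A *word* is a finite string $\gamma$ of letters $\mathsf E,\mathsf N$, viewed as a path from $(0,0)$ with east and north steps. Its vertex after $s$ steps is $\gamma(s)$, and we put $\gamma(s)=\gamma(|\gamma|)$ for $s>|\gamma|$. For nonnegative integers $u_1,\dots,u_{U+1}$, write
$$[u]=\mathsf E^{u_1}\mathsf N\mathsf E^{u_2}\mathsf N\cdots\mathsf N\mathsf E^{u_{U+1}},\qquad \xi_j([u])=u_1+\dots+u_j\quad(0\le j\le U+1).$$
One can turn $[u]$ into $[u']$ by $\sum_j|u_j-u'_j|$ insertions and deletions. For a sequence $r$, put $\nabla r_j=r_j-r_{j-1}$.

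## 2. Labellings

Fix a finite set $P$ in general position, with distinct first coordinates, in which every subset in convex position has at most $n$ points. Write $p\prec q$ if $p$ is to the left of $q$.

List the distinct slopes determined by $P$ in decreasing order, and let $t(p,q)\in\{1,\dots,T\}$ be the *rank* of the slope of $pq$ in this list. A left-to-right chain is a *cap* if its edge ranks strictly increase, and a *cup* if they strictly decrease. Its *length* is its number of edges.

An *$(A,U)$-labelling* of $X\subseteq P$ gives each $p\in X$ nondecreasing integer functions $x_p,y_p$ on $\{0,\dots,T+1\}$, with $(x_p,y_p)$ running from $(0,0)$ to $(A,U)$, such that
$$x_q(t)-x_p(t)\ge1,\qquad y_p(t)-y_q(t)\ge1\qquad\text{for }p\prec q,\ t=t(p,q).\tag{1}$$
We associate with $p$ a word $\gamma_p$ of length $A+U$ passing through all the vertices $(x_p(t),y_p(t))$.

The conditions on $x$ and on $y$ are independent. They can be met as follows, for $1\le t\le T$.

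* If $X$ has no cap longer than $A$, let $x_p(t)$ be the greatest length of a cap in $X$ ending at $p$ with all ranks at most $t$.
* If $X$ has no cup longer than $U$, let $U-y_p(t)$ be the greatest length of a cup in $X$ ending at $p$ with all ranks at least $t$.

By general position, no edge ending at $p$ has rank $t(p,q)$. So at $t=t(p,q)$ these chains extend to $q$, which gives (1). In particular, $P$ has an $(n,n)$-labelling.

Call two families of words $(\gamma_p)_{p\in X}$ and $(\gamma'_p)_{p\in X}$ *$\mathsf E$-compatible* if the former all end at $(A,U)$, the latter all end at $(A',U)$ with $A'\le A$, and for all $p\ne q$ there is $j$ with
$$\big(\xi_j(\gamma_p)-\xi_j(\gamma_q)\big)\big(\xi_j(\gamma'_p)-\xi_j(\gamma'_q)\big)>0.\tag{2}$$
Define *$\mathsf N$-compatible* by exchanging the two letters.

**Lemma 2.** *An $(A,U)$-labelling and an $(A',U)$-labelling of $X$, with $A'\le A$ and the same functions $y_p$, give $\mathsf E$-compatible families. The symmetric statement holds when the functions $x_p$ are the same. In particular, the words of a labelling are distinct.*

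*Proof.* Let $p\prec q$, $t=t(p,q)$ and $j=y_p(t)$. Since $y_q(t)<j$,
$$\xi_j(\gamma_p)\le x_p(t)<x_q(t)\le\xi_j(\gamma_q).$$
The same $j$ works for the second labelling. For the symmetric statement use $j=x_q(t)$. ∎

The next proof uses the supporting-edge argument of [9].

**Lemma 3.** *Suppose $X$ has an $(A,U)$-labelling in which all the differences in (1) are at most $G$. Let $0\le K\le\min(A,U)$ be an integer with $A+U\ge n+2G+4K$. Then $X$ is a union of five sets, each of which has no cap longer than $A-K$ or has no cup longer than $U-K$.*

*Proof.* Call a cap *long* if its length exceeds $A-K$, and a cup *long* if its length exceeds $U-K$. We first show that the following configuration cannot occur in $X$: a long cap and a long cup with a common first point $p$, and, entirely to their right, a long cap and a long cup with a common last point $q$.

The upper hull of the two caps consists of a prefix of the left cap, an edge $ab$, and a suffix of the right cap. Put $t=t(a,b)$. The omitted part of the left cap starts at $a$ and has ranks greater than $t$. By (1) and monotonicity, its length is at most $A-x_a(t)$. The omitted part of the right cap ends at $b$ and has ranks less than $t$, so its length is at most $x_b(t)$. Thus at most $A+G$ edges are omitted, and we get a cap from $p$ to $q$ longer than $A-2K-G$.

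Likewise, if $a'b'$ is the lower hull edge joining the cups and $t'$ is its rank, at most $y_{a'}(t')+U-y_{b'}(t')\le U+G$ edges are omitted. This gives a cup from $p$ to $q$ longer than $U-2K-G$. The cap and cup form a convex polygon with more than $n$ vertices, a contradiction.

Let $X_-$ be the longest initial segment of $X$ containing no long cap and long cup with a common first point. Remove the next point, if there is one, and let $X_+$ be the rest. By the above, $X_+$ contains no long cap and long cup with a common last point. Split $X_-$ according to whether a point starts a long cap in $X_-$. Split $X_+$ according to whether a point ends a long cap in $X_+$. The removed point is the fifth set. ∎

## 3. Smooth weights

A positive function $w$ on words is *$\varepsilon$-smooth* if inserting or deleting one letter changes $\ln w$ by at most $\varepsilon$. Put
$$\|w\|=\sum_{|\gamma|\le5n}2^{-|\gamma|}w(\gamma).$$

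We will repeatedly use the following form of Jensen's inequality. Suppose $\sum_{p\in X}w(\gamma_p)\ge2^{S-R}\|w\|$ with $R\ge1$, and choose $p$ with probability proportional to $w(\gamma_p)$. Then, for any real function $\Phi$,
$$\sum_p w(\gamma_p)e^{\Phi(p)}=O(2^S\|w\|)\quad\Longrightarrow\quad \mathbb E\,\Phi\le O(R).\tag{3}$$

### Regular windows

Cut a word into consecutive *$\ell$-windows* of $\ell$ letters, leaving a final shorter piece. A window is *regular* if it contains at least $\ell/100$ occurrences of each of the consecutive patterns $\mathsf{NEN}$ and $\mathsf{NEEN}$. It then contains at least $\ell/100$ copies of each letter. Let $I_\ell(\gamma)$ be the number of irregular $\ell$-windows of $\gamma$.

**Lemma 4.** *There are absolute constants $c_*,C_0>0$ with the following property. Put $H=\lceil C_0L\rceil$. If $w$ is $c_*$-smooth and $\ell\ge H$, then*
$$\sum_{|\gamma|\le5n}2^{-|\gamma|}w(\gamma)\,e^{c_*\ell I_\ell(\gamma)}\le2\|w\|.$$

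*Proof.* Split a uniformly random word of length $\ell$ into pieces of four letters. Each equals $\mathsf{NENN}$ with probability $1/16$, and likewise $\mathsf{NEEN}$. By Hoeffding's inequality, for a suitable $c_*$ and large $\ell$, the word is irregular with probability at most $e^{-4c_*\ell}$.

Now choose a word of a fixed length at most $5n$ with probability proportional to $w$. Rewriting one window changes $\ln w$ by at most $2c_*\ell$. So, given all other letters, that window is irregular with probability at most $e^{-2c_*\ell}$. Revealing the windows in turn gives $\mathbb E\,e^{c_*\ell I_\ell}\le(1+e^{-c_*\ell})^{5n}\le2$ if $C_0$ is large. Sum over the lengths. ∎

### A partition of unity

**Lemma 5.** *For every integer $\Delta\ge1$ there are $O(L^2/\Delta)$-smooth functions $\phi_Z$, indexed by a set of finite sequences $Z$ in $\mathbb Z^2$, such that $\sum_Z\phi_Z\equiv1$ and*
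$$\sum_{Z:\ v\text{ fits }Z}\phi_Z(v)\ge\tfrac12\qquad\text{whenever }|v|\le5n.$$
*Here a word $v$ fits $Z$ if its vertex set is within Hausdorff distance $4\Delta$ of the set of entries of $Z$.*

*Proof.* Let $J\in[5n,10n)$ be a power of two, and let $\lambda=10L/\Delta$. Take random integers $\eta_1,\dots,\eta_J$, and a random vector $\zeta_I\in\mathbb Z^2$ for each dyadic interval $I\subseteq\{1,\dots,J\}$. All coordinates are independent, and each takes the value $a\in\mathbb Z$ with probability proportional to $e^{-\lambda|a|}$. Put $s_0=0$ and, for $1\le i\le J$,
$$s_i=s_{i-1}+2\Delta+\eta_i,\qquad t_i=\max(s_0,\dots,s_i),\qquad Z_i=v(t_i)+\sum_{I\ni i}\zeta_I .$$
Let $\phi_Z(v)>0$ be the probability of the output $Z=(Z_1,\dots,Z_J)$.

We have $\mathbb E\,e^{\lambda|\eta_1|/2}=\tanh(\lambda/2)/\tanh(\lambda/4)\le2$. Hence a sum of at most $1+\log_2J$ independent copies of $\eta_1$ exceeds $\Delta$ in absolute value with probability at most $2Je^{-5L}$. By a union bound, with probability at least $1/2$ all steps $s_i-s_{i-1}$ lie in $[\Delta,3\Delta]$ and each $Z_i$ is within $\Delta$ of $v(t_i)$. If $|v|\le5n$, then in this event $v$ fits $Z$.

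For smoothness, let $v'$ arise from $v$ by inserting a step $\mathbf d$ after the first $a$ letters. Then $v'(t)=v(t)$ for $t\le a$, and $v'(t+1)=v(t)+\mathbf d$ for $t\ge a$. Let $k\ge0$ be least with $s_k\ge a$, and let $k'>k$ be least with $s_{k'}\ge s_k$. An index that does not exist is taken to be $\infty$.

If $k<J$, increase $\eta_{k+1}$ by one. This is a bijection on the sequences $\eta$, because it does not change $k$. The new times satisfy $t'_i=t_i$ for $i<k'$ and $t'_i=t_i+1$ for $i\ge k'$. Also $t_i=s_k$ for $k\le i<k'$. Therefore $v'(t'_i)-v(t_i)$ is zero for $i<k$, is a fixed vector of norm at most $1$ for $k\le i<k'$, and is $\mathbf d$ for $i\ge k'$.

Every interval is a disjoint union of $O(L)$ dyadic intervals. So we can cancel these differences by translating $O(L)$ of the $\zeta_I$ by bounded vectors determined by $\eta$. We obtain a bijection of the sample space that matches the output for $v$ with the output for $v'$, and changes probabilities by a factor $e^{O(\lambda L)}$. ∎

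### Dithering

We now define a random refinement of a word. Its purpose is to make weights behave well under horizontal shifts by half a step. Fix an integer $B\ge H$, to be specified in Theorem 7. Put $f(a)=\binom{2a}{a}4^{-a}$. Since $\sum_a f(a)x^a=(1-x)^{-1/2}$, we have the discrete arcsine identity
$$\sum_{a=0}^b f(a)f(b-a)=1.\tag{4}$$

Given $M\subseteq\{1,\dots,U+1\}$, cut the index set $\{0,\dots,U+1\}$ between $j-1$ and $j$ for each $j\in M$. Call the resulting intervals *segments*.

For an integer vector $v=(v_1,\dots,v_{U+1})$, put $F_M(v)=0$ if $v_j\le1$ for some $j\in M$. Otherwise, glue adjacent segments across every $j\in M$ with $v_j=2$. Then let $F_M(v)$ be the product, over the resulting pieces, of $f(\text{number of segments in the piece})$.

To *dither* $\gamma=[u]$, do the following.

1. Mark each $j$ with $u_j\ge1$ independently with probability $1/B$. Let $M$ be the marked set.
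2. Choose $\beta=(\beta_0,\dots,\beta_{U+1})\in\{0,1\}^{U+2}$, constant on segments, with probability $F_M(2u+\nabla\beta)$.
3. Output $[2u+\nabla\beta]$.

To see that the second step defines a probability distribution, glue segments across every $j\in M$ with $u_j=1$, and call the resulting pieces *clusters*. Marks with $u_j\ge2$ have $2u_j+\nabla\beta_j\ge3$, so $F_M$ factorizes over clusters. On a cluster of $b$ segments, the choices of $\beta$ with nonzero weight are $0^a1^{b-a}$, with weight $f(a)f(b-a)$. By (4) these weights sum to one. In particular, the choices on different clusters are independent.

Let $(D_{\mathsf E}\psi)(\gamma)$ be the expected value of $\psi$ at the output. Define $D_{\mathsf N}$ by exchanging the letters. The procedure above changes only the lengths of the maximal $\mathsf E$-runs, keeps them positive, and depends only on the list of these lengths. Hence
$$D_{\mathsf E}D_{\mathsf N}=D_{\mathsf N}D_{\mathsf E}.\tag{5}$$

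**Lemma 6.** *Let $\psi$ be $\varepsilon$-smooth, and let $w_M(\gamma)$ be the expected value of $\psi$ at the output, given $M$. Adding or removing one mark changes $\ln w_M(\gamma)$ by $O(\varepsilon)$. Moreover, $D_{\mathsf E}\psi$ is $O(\varepsilon)$-smooth. The constants do not depend on $B$.*

*Proof.* Adding a mark replaces one cluster by one or two clusters. Couple the choices of $\beta$ to agree on all other clusters. Since $\beta$ changes at most once inside a cluster, the outputs differ by $O(1)$ insertions and deletions. This proves the first claim.

Inserting a letter replaces at most one maximal $\mathsf E$-run by at most two. Couple the marks on all other runs. Erase any marks on the exceptional runs, at the cost of a factor $e^{O(\varepsilon)}$. The same random corrections can now be applied to the marked runs of both words. The outputs then differ by at most two insertions. ∎

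## 4. Rigidity

**Theorem 7.** *There is an absolute constant $C_1$ such that the following holds with $B=\lceil C_1L^3\rceil$. Let $\psi$ be $\varepsilon$-smooth, where $\varepsilon\le1/(C_1BL)$, and let $w=D_{\mathsf E}\psi$. Let $(\gamma_p)$ and $(\gamma'_p)$ be $\mathsf E$-compatible, with $|\gamma_p|=S\le2n$. Suppose that, for some $R\ge1$,*
$$\sum_p w(\gamma_p)\ge2^{S-R}\|w\|.$$
*Choose $p$ with probability proportional to $w(\gamma_p)$, and write $\gamma_p=[u]$ and $\gamma'_p=[u']$. Then*
$$\mathbb E\sum_j|u_j-u'_j|=O(L^3R).$$

*Proof.* All implied constants in this proof are independent of $C_1$. By Lemma 6, $w$ is $O(\varepsilon)$-smooth. We usually suppress $p$ from the notation. Call $j$ a *defect* if $u_j\ne u'_j$, and put $m=\sum_j|u_j-u'_j|$. There are at most $m$ defects.

We will assign disjoint "tubes" to the points, and construct two measures for which defects make a tube larger. The first measure detects changes on scales above $B$. The second detects all defects, but can be used only after the large-scale changes have been bounded.

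**Step 0: grouping the defects.** Split $\{1,\dots,U+1\}$ into consecutive *groups* of $H$ indices, the last possibly shorter. Let $k$ be the number of groups containing a defect. A group is *heavy* if $\sum u_j$ or $\sum u'_j$ over it exceeds $300H$, and *light* otherwise. Put $I=I_H(\gamma)+I_H(\gamma')$.

Suppose the larger of these two sums is $a>300H$. The corresponding part of $\gamma$ or $\gamma'$ has length at least $a$ and contains at most $H$ letters $\mathsf N$. It contains at least $a/H-2$ windows of length $H$, of which at most $100$ are regular. So it contains at least $a/(2H)$ irregular windows. Consequently there are at most $I$ heavy groups, and
$$m\le600Hk+4HI.$$

The words in each family are distinct, and $w(\gamma')\ge e^{-O(\varepsilon m)}w(\gamma)$. Lemma 4 and (3) therefore give $H\,\mathbb EI=O(R+\varepsilon\,\mathbb Em)$ and $\mathbb EI_B(\gamma)=O(R)$. As $\varepsilon$ is small, it follows that
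$$\mathbb Em=O(R+L\,\mathbb Ek),\qquad \mathbb EI=O(R+\varepsilon\,\mathbb Ek).\tag{6}$$

**Step 1: disjoint tubes.** Independently of $p$, choose a uniform bit $\tau$ and a function $g:\mathbb Z\to\mathbb Z$ with $g(0)=0$ whose increments are independent uniform bits. Put
$$z_j=2\xi_j(\gamma)-g\big(\xi_j(\gamma)-\xi_j(\gamma')\big)+\tau,\qquad \sigma_j=z_j\bmod2\qquad(0\le j\le U+1).$$
Then
$$\nabla z_j\text{ lies between }2u_j\text{ and }u_j+u'_j.\tag{7}$$
In particular, $z$ is nondecreasing, $\sum_j|\nabla z_j-2u_j|\le m$, and $\sigma$ changes only at defects.

Let $\mathcal R$ be the set of nondecreasing integer sequences $(r_0,\dots,r_{U+1})$ with $0\le r_0\le2$ and $r_{U+1}\le2A+2$. The *tube* $\mathcal T_p$ consists of all nondecreasing $r$ with $r_j-z_j\in\{0,1\}$ for every $j$. Since $A'\le A$, we have $\mathcal T_p\subseteq\mathcal R$.

The function $(a,b)\mapsto2a-g(a-b)$ is nondecreasing in each variable, and increases by $2$ when both variables increase by $1$. By (2), the sequences $z$ of distinct points differ by at least $2$ in some coordinate. Thus, for every $g$ and $\tau$, the tubes are pairwise disjoint.

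Next we define a coarse version $\bar\sigma$ of $\sigma$. Cut $\gamma$ into its $B$-windows and the final shorter piece. Assign each index $1\le j\le U$ to the piece containing the $j$th letter $\mathsf N$. A piece is *good* if it is a regular window with fewer than $B/200$ defects. A good piece has at least $B/200$ indices with $u_j=u'_j=1$, and at least $B/200$ with $u_j=u'_j=2$.

Let $\bar\sigma$ be constant on each piece. On a good piece, use a majority value of $\sigma_j$ among its indices with $u_j=u_j'=1$. On any other piece, use any value that $\sigma$ takes there. At $j=0$ and $j=U+1$, put $\bar\sigma_j=\sigma_j$.

Let $h$ be the number of changes in $\bar\sigma$. Every index at which $\bar\sigma$ and $\sigma$ disagree is within $B$ of a defect, so
$$|\{j:\bar\sigma_j\ne\sigma_j\}|\le3Bk.\tag{8}$$

**Step 2: the first measure.** We show that
$$\mathbb Eh=O(R+\mathbb Em/B).\tag{9}$$

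Fix $g$ and $\tau$. For $r\in\mathcal R$, let $v=\nabla r$ and $V=\{j:v_j>0\}$, and define
$$Q_1(r)=\sum_M B^{-|M|}(1-1/B)^{|V\setminus M|}F_M(v).$$
The sum is over all $M\subseteq V$ containing every $j$ for which $v_j$ is odd.

Write $r=2\xi^*+\beta$ with $\xi^*$ integral and $\beta_j\in\{0,1\}$. A set $M$ contains every $j$ with $v_j$ odd exactly when $\beta$ is constant on its segments. If in addition $F_M(v)>0$, then $v$ and $\nabla\xi^*$ have the same support, and it contains $M$. So $Q_1(r)$ is exactly the probability that dithering $[\nabla\xi^*]$ chooses $\beta$. There are two possible values of $\xi^*_0$, and $[\nabla\xi^*]$ has length at most $S+1$. Hence
$$\sum_{r\in\mathcal R}Q_1(r)\psi([\nabla r])\le2^{S+2}\|w\|.\tag{10}$$

Now fix $p$. Call $j$ *eligible* if $u_j=u'_j\ge1$. Let $\pi$ be the law of a set containing each eligible index independently with probability $1/B$. Fix such a set $M$, with its segments and clusters defined from $u$.

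Assigning a parity to each segment determines a sequence $r$ with these parities and with $r_j-z_j\in\{0,1\}$. Put $v=\nabla r$. For $j\in M$ we have $v_j\ge1$. For $j\notin M$, the number $v_j$ is even and within $1$ of $\nabla z_j$. It is therefore nonnegative, and it equals $2u_j$ unless $j$ is a defect. Thus $r\in\mathcal T_p$, and the term of $M$ in $Q_1(r)$ is at least
$$(1-1/B)^m\,\pi(M)F_M(v).$$

Again $F_M(v)$ factorizes over clusters. At a mark $j$ inside a cluster we have $\nabla z_j=2$, and there are three cases.

* Keeping the parity gives $v_j=2$.
* Changing it from $\sigma_j$ to $1-\sigma_j$ gives $v_j=3$.
* The opposite change gives $v_j=1$, and weight zero.

So, on a cluster of $b$ segments, the assignments with at most one change have total weight $2f(b)+\sum_{0<a<b}f(a)f(b-a)=1$, whatever $\sigma$ is.

Call a cluster *special* if it has three segments and $\sigma$ differs at its two inner marks. A special cluster admits a further assignment, with two changes and weight $f(1)^3=1/8$. Let $s(M)$ be the number of special clusters. The assignments just listed have total weight $(9/8)^{s(M)}$. Normalize their weights to obtain a random $r$.

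On a cluster where $\sigma$ is constant, $r-z$ has the same law as the vector $\beta$ used to dither $\gamma$ with marks $M$. Couple the two to agree on these clusters. There are at most $m$ other clusters. Inside each of them, $\beta$ changes at most once, while $r-z$ changes only at defects and at no more than two marks. Together with (7), this gives
$$\sum_j|\nabla r_j-2u_j-\nabla\beta_j|=O(m).$$
Since $\psi$ is $\varepsilon$-smooth and $\varepsilon\le1/B$, we obtain
$$\sum_{r\in\mathcal T_p}Q_1(r)\psi([\nabla r])\ge e^{-O(m/B)}\,\mathbb E_\pi\big[w_M(\gamma)(9/8)^{s(M)}\big].$$

Erasing the marks at defects and using Lemma 6 shows that $\mathbb E_\pi w_M(\gamma)\ge e^{-O(\varepsilon m)}w(\gamma)$. Let $\pi'(M)$ be the probability distribution proportional to $\pi(M)w_M(\gamma)$. By Jensen's inequality,
$$\sum_{r\in\mathcal T_p}Q_1(r)\psi([\nabla r])\ge e^{-O(m/B)}\,w(\gamma)\,(9/8)^{\mathbb E_{\pi'}s}.\tag{11}$$

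By Lemma 6, under $\pi'$ each eligible index is marked with conditional probability between $1/(2B)$ and $2/B$, given all other marks.

Consider four consecutive good pieces such that $\bar\sigma$ differs on the middle two. There are at least $(B/400)^4$ choices of eligible indices $j_1<j_2<j_3<j_4$, one in each piece, with
$$u_{j_1}=u_{j_4}=2,\qquad u_{j_2}=u_{j_3}=1,\qquad\sigma_{j_2}\ne\sigma_{j_3}.$$
With probability at least $(2B)^{-4}(1-2/B)^{4B}$ these are four consecutive marks, in which case they delimit a special cluster. So each such quadruple of pieces contributes at least a positive absolute constant to $\mathbb E_{\pi'}s$.

At most $1+I_B(\gamma)+200m/B$ pieces are not good. Therefore, for an absolute constant $c>0$,
$$\mathbb E_{\pi'}s\ge ch-O\big(1+I_B(\gamma)+m/B\big).$$
Sum (11) over the disjoint tubes, and apply (10) and (3). Since $\mathbb EI_B(\gamma)=O(R)$, averaging over $g$ and $\tau$ gives (9).

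**Step 3: the second measure.** Put $\kappa=1/(2000H)$ and $c_i=\min\{\kappa(i+1),1/2\}$ for $i\ge-1$. This sequence is nondecreasing and concave, and $c_{-1}=0$. For integers $a,b$, put $\theta(a,b)=0$ if $b<a$, and otherwise
$$\theta(a,b)=\begin{cases}c_i&\text{if }b-a=2i+1,\\ 1-c_i&\text{if }b-a=2i\text{ and }a\text{ is even},\\ 1-c_{i-1}&\text{if }b-a=2i\text{ and }a\text{ is odd}.\end{cases}$$
Define a measure on $\mathcal R$ by $Q_2(r)=\prod_{j=1}^{U+1}\theta(r_{j-1},r_j)$. We claim that, for every $p$ and an absolute constant $c'>0$,
$$\mathbb E_{g,\tau}\ln Q_2(\mathcal T_p)\ge c'(k-I-1)/L.\tag{12}$$

Index the two elements of $\{z_j,z_j+1\}$ by their parities $0,1$. Then $Q_2(\mathcal T_p)=(1,1)\,\Theta_1\cdots\Theta_{U+1}\,(1,1)^{\mathsf T}$. With $i=\lfloor\nabla z_j/2\rfloor$, the matrix $\Theta_j$ depends on $(\sigma_{j-1},\sigma_j)$ as follows:
$$(0,0):\ \begin{pmatrix}1-c_i&c_i\\c_{i-1}&1-c_{i-1}\end{pmatrix},\qquad(1,1):\ \begin{pmatrix}1-c_i&c_{i-1}\\c_i&1-c_{i-1}\end{pmatrix},$$
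$$(0,1):\ \begin{pmatrix}1-c_{i+1}&c_i\\c_i&1-c_{i-1}\end{pmatrix},\qquad(1,0):\ \begin{pmatrix}1-c_i&c_i\\c_i&1-c_i\end{pmatrix}.$$

Let $a_j$ be the sum of the entries of $(1,1)\Theta_1\cdots\Theta_j$, and let $b_j$ be its second entry minus its first. Thus $a_0=2$ and $b_0=0$.

Each of the four matrices satisfies $\Theta_{11}-\Theta_{10}\ge\Theta_{00}-\Theta_{01}\ge0$, so $b_j\ge0$ by induction. In each matrix the second row sum is at least the first. The two row sums add to at least $2$, using concavity in the case $(0,1)$. Hence $a_j$ is nondecreasing.

Consider a full light group $\{s+1,\dots,s+H\}$. By (7), $\sum(\nabla z_j+1)\le901H$ over this group. So all the $c_i$ in its matrices equal $\kappa(i+1)$, and in all four cases
$$a_j=a_{j-1}+\kappa\sigma_jb_{j-1},\qquad b_j=\big(1-\kappa(\nabla z_j+1)\big)b_{j-1}+\kappa(1-\sigma_{j-1})a_{j-1}.$$
The product of the factors $1-\kappa(\nabla z_j+1)$ over the group is at least $1/2$. It follows that
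$$a_{s+H}\ge a_s(1+\kappa^2Y/2)\ge a_s\,e^{\kappa^2Y/4},$$
where $Y\le H^2$ counts the pairs $i,j\in[s,s+H]$ with $j\ge i+2$, $\sigma_i=0$ and $\sigma_j=1$.

Put $\delta_j=\xi_j(\gamma)-\xi_j(\gamma')$. If $\delta_i\ne\delta_j$, then $(\sigma_i,\sigma_j)$ is uniform on $\{0,1\}^2$. Suppose the group contains a defect $j$, so that $\delta_{j-1}\ne\delta_j$. At least $H-3$ indices $i\in[s,s+H]$ are at distance at least $2$ from both $j-1$ and $j$. For each of them, $\delta_i$ differs from $\delta_{j-1}$ or from $\delta_j$. Hence $\mathbb E_{g,\tau}Y\ge(H-3)/4$.

At least $k-I-1$ full light groups contain a defect. This proves (12).

**Step 4: weighting the second measure.** For the moment, let $\bar\sigma$ be any fixed binary sequence with $h$ changes. For $r\in\mathcal R$, let $\hat z_j$ be the element of $\{r_j-1,r_j\}$ with parity $\bar\sigma_j$. Since $\nabla\hat z_j\ge-1$, we may define a word
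$$\hat\gamma(r,\bar\sigma)=[\hat u],\qquad\hat u_j=\lceil\nabla\hat z_j/2\rceil.$$
Its length is at most $S+h+2\le5n$. Given $\bar\sigma$, this word determines $\nabla\hat z$, and there are at most two choices for $\hat z_0$.

The sequences $r$ giving a fixed $\hat z$ have total $Q_2$-measure at most $2^{h+1}$. To see this, bound $\theta$ by $1$ at the $h$ changes. On each of the $h+1$ remaining stretches, the matrices are all of type $(0,0)$, hence row-stochastic, or all of type $(1,1)$, hence column-stochastic. Each stretch therefore contributes exactly $2$. Thus
$$\sum_{r\in\mathcal R}Q_2(r)\,w(\hat\gamma(r,\bar\sigma))\le2^{S+2h+4}\|w\|.$$
There are at most $2(5n)^h$ binary sequences with $h$ changes, so
$$\sum_{\bar\sigma}(40n)^{-h(\bar\sigma)}\sum_{r\in\mathcal R}Q_2(r)\,w(\hat\gamma(r,\bar\sigma))=O(2^S\|w\|).\tag{13}$$

Now let $\bar\sigma$ be the sequence assigned to $p$ in Step 1, and let $r\in\mathcal T_p$. Then $\hat z_j=z_j$ wherever $\bar\sigma_j=\sigma_j$, and $|\hat z_j-z_j|=1$ elsewhere. By (7) and (8), $\sum_j|\hat u_j-u_j|\le m+6Bk$. The tubes are disjoint and $w$ is $O(\varepsilon)$-smooth, so (13) gives
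$$\sum_p w(\gamma_p)\,Q_2(\mathcal T_p)\,e^{-O(Lh+\varepsilon m+\varepsilon Bk)}=O(2^S\|w\|).$$

Apply (3), average over $g$ and $\tau$, and use (12). We obtain
$$\mathbb Ek/L=O\big(R+\mathbb EI+L\,\mathbb Eh+\varepsilon\,\mathbb Em+\varepsilon B\,\mathbb Ek\big).$$
Substituting (6) and (9) yields
$$\mathbb Ek\le O(L^2R)+O\!\left(\frac{L^3}{B}+\varepsilon BL\right)\mathbb Ek\le O(L^2R)+O(1/C_1)\,\mathbb Ek.$$
For $C_1$ large, this gives $\mathbb Ek=O(L^2R)$. By (6), $\mathbb Em=O(L^3R)$. ∎

By exchanging the letters, Theorem 7 also holds for $\mathsf N$-compatible families and weights $D_{\mathsf N}\psi$.

## 5. Proof of Theorem 1

Fix $B$ as in Theorem 7. We will choose absolute constants $C_2$ and then $C_3$.

A *state* consists of a set $X\subseteq P$, an $(A,U)$-labelling of $X$, and a positive function $\psi$ on words, such that
$$A,U\le n,\qquad R:=A+U-n>0,\qquad\psi\text{ is }(C_2L^2/R)\text{-smooth}.$$
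Its *mass* is
$$\alpha=\frac1{\|w\|}\sum_{p\in X}w(\gamma_p),\qquad\text{where }w=D_{\mathsf E}D_{\mathsf N}\psi.$$
The words $\gamma_p$ are distinct and have length $n+R$, so
$$\alpha\le2^{n+R}.\tag{14}$$

**Claim.** *If a state has $\alpha\ge2^n$ and $R\ge C_3L^6$, then there is a state with $R'\le0.9R$ and mass $\alpha'\ge2^{-O(L^5)}\alpha$.*

*Proof.* Put $\ell=\lfloor R/12\rfloor$, $\Delta=\lfloor\ell/1800\rfloor$ and $K=\lfloor R/8\rfloor$.

**(i) Localize.** The functions $\phi_Z$ of Lemma 5 are $(C'L^2/R)$-smooth for an absolute constant $C'$. We take $C_2=9C'$. Put $w_Z=D_{\mathsf E}D_{\mathsf N}(\psi\phi_Z)$.

Dithering a word $\gamma$ in both letters gives a word with the same pattern of runs. The endpoints of its runs are within distance $1$ of twice the corresponding endpoints in $\gamma$. So its length is at most $2|\gamma|+2$, and its vertex set is within Hausdorff distance $2$ of the doubled vertex set of $\gamma$.

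Let $X_Z$ consist of those $p\in X$ for which some possible output of dithering $\gamma_p$ in both letters fits $Z$. By Lemma 5,
$$\sum_Z\|w_Z\|=\|w\|,\qquad\sum_Z\sum_{p\in X_Z}w_Z(\gamma_p)\ge\frac12\sum_{p\in X}w(\gamma_p).$$
Hence, for some $Z$, the set $X_Z$ has mass at least $\alpha/2$ with respect to $w_Z$. Fix this $Z$, and measure all masses with respect to $w_Z$ from now on. The function $\psi'=\psi\phi_Z$ is $\varepsilon$-smooth, where $\varepsilon=10C'L^2/R$. By Lemma 6, $w_Z$ is $O(\varepsilon)$-smooth.

For $p,q\in X_Z$, the vertex sets of $\gamma_p$ and $\gamma_q$ are within Hausdorff distance $4\Delta+2\le6\Delta$. Vertices within distance $6\Delta$ occur at step numbers differing by at most $12\Delta$. Therefore
$$\|\gamma_p(s)-\gamma_q(s)\|_\infty\le18\Delta\le\ell/100\qquad\text{for all }s.\tag{15}$$

**(ii) Bound the differences in (1).** As in [9], we record exact positions on a few exceptional intervals. By Lemma 4 and (3), the weighted mean of $I_\ell(\gamma_p)$ over $X_Z$ is $O(R/\ell)=O(1)$. By Markov's inequality, points with $O(1)$ irregular $\ell$-windows carry at least half of the mass.

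For each such point, record which windows are irregular and the vertices at which they start. There are $n^{O(1)}$ possible records. Choose a class $X_1$ with a common record and mass at least $n^{-O(1)}\alpha$.

Let $p,q\in X_1$ and $0\le s\le s'\le A+U$. If $s'-s\ge2\ell$, then $[s,s']$ contains a whole window, and we claim that $\gamma_p(s)\le\gamma_q(s')$ coordinatewise. If the window is irregular, the two paths share its first vertex. If it is regular, $\gamma_p$ advances across it by at least $\ell/100$ in each coordinate, and (15) applies.

The two vertices compared in (1) are incomparable, so their step numbers differ by less than $2\ell$. By (15), all differences in (1) for pairs in $X_1$ are at most $G=3\ell\le R/4$.

**(iii) Shorten.** We have $2G+4K\le R$ and $K\le R\le\min(A,U)$. Lemma 3 gives a set $X'\subseteq X_1$, with at least one fifth of the mass of $X_1$, that has no cap longer than $A-K$ or no cup longer than $U-K$.

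In the first case, keep the functions $y_p$ and replace the $x_p$ to obtain an $(A-K,U)$-labelling of $X'$. In the second case, keep the $x_p$ and obtain an $(A,U-K)$-labelling. By Lemma 2, the old words $\gamma_p$ and the new words $\gamma'_p$ on $X'$ are $\mathsf E$-compatible or $\mathsf N$-compatible, respectively.

**(iv) Compare the weights.** By (5),
$$w_Z=D_{\mathsf E}(D_{\mathsf N}\psi')=D_{\mathsf N}(D_{\mathsf E}\psi').$$
Both inner functions are $O(\varepsilon)$-smooth, and $\varepsilon\le10C'/(C_3L^4)$. For $C_3$ large, they meet the smoothness hypothesis of Theorem 7. With the old words, $X'$ has mass at least $n^{-O(1)}\alpha\ge2^{(n+R)-2R}$.

So Theorem 7 applies, with $2R$ in place of $R$. On weighted average, $\gamma'_p$ arises from $\gamma_p$ by $O(L^3R)$ insertions and deletions. By smoothness and Jensen's inequality,
$$\sum_{p\in X'}w_Z(\gamma'_p)\ge e^{-O(\varepsilon L^3R)}\sum_{p\in X'}w_Z(\gamma_p)\ge2^{-O(L^5)}\,\alpha\,\|w_Z\|.$$
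Finally, $R'=R-K$ satisfies $0<R'\le0.9R$, so $\varepsilon\le C_2L^2/R'$. Thus $X'$, the new labelling and $\psi'$ form the required state. ∎

Start with $X=P$, an $(n,n)$-labelling and $\psi\equiv1$. This state has $R=n$ and mass $|P|/(5n+1)$. Apply the claim for as long as its hypotheses hold, which is at most $O(L)$ times.

The final state has mass less than $2^n$ or has $R<C_3L^6$. By (14), its mass is in either case at most $2^{n+C_3L^6}$. Therefore
$$|P|\le(5n+1)\cdot2^{O(L)\cdot O(L^5)}\cdot2^{n+C_3L^6}=2^{n+O(L^6)}.$$
After a rotation, this applies to every set in general position with no $n$ points in convex position. This proves Theorem 1 for large $n$. Increasing $C$ covers the remaining values. ∎
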